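# A sharp spectral gap for automorphisms of compact Kähler manifolds, and uniqueness of Green currents

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be an automorphism of a compact Kähler manifold, with dynamical degrees $d_j$. We prove that all eigenvalues of $f^*$ on $H^{p,p}$ except one have modulus at most $\sqrt{d_{p-1}d_{p+1}}$. The bound is sharp. In particular, if one dynamical degree exceeds the others, the standard hypothesis of "simple action on cohomology" holds automatically. Such an automorphism therefore has a unique measure of maximal entropy, which is exponentially mixing and describes the distribution of periodic points. For every automorphism of positive entropy, the main Green current is unique. The tool is a new inequality of Hodge index type for arbitrary closed $(p,p)$-forms, which also applies to meromorphic maps.

## 1. Introduction

All manifolds are connected. Let $(X,\omega)$ be a compact Kähler manifold of dimension $k\ge2$, and let $f$ be a dominant meromorphic self-map of $X$. Put
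$$\deg_j(f)=\int_X f^*(\omega^j)\wedge\omega^{k-j},\qquad d_j=\lim_{n\to\infty}\deg_j(f^n)^{1/n}.$$
We use the following standard facts [DS1, DS2, G]. The norm of $(f^n)^*$ on $H^{j,j}(X,\mathbb R)$ is comparable to $\deg_j(f^n)$. The $d_j$ are bimeromorphic invariants and form a log-concave sequence. If $f$ is holomorphic, its topological entropy is $h(f)=\max_j\log d_j$, by Gromov and Yomdin.

For $1\le p\le k-1$ set
$$q=k-p,\qquad s_p=\sqrt{d_{p-1}d_{p+1}}\le d_p .$$
Call $p$ a *break* if $s_p<d_p$. The map is *cohomologically hyperbolic* if one dynamical degree $d_p$ is strictly larger than the others. A holomorphic map has *simple action on cohomology* if, in addition, $d_p$ is an algebraically simple eigenvalue of $f^*$ on $H^{p,p}$ and all other eigenvalues have smaller modulus.

### Previous results

Dinh and Sibony [DS1] proved two main theorems for automorphisms.

* If $d_p>d_{p-1}$, suitably normalized Cesàro means of $(f^n)^*\omega^p$ converge to a *Green current*, that is, a nonzero positive closed current $T$ with $f^*T=d_pT$. The sufficiently regular Green currents form a finite-dimensional cone (Theorem 4.1).
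* If the dynamical degrees are distinct, there is a mixing invariant measure that charges neither pluripolar sets nor sets of small Hausdorff dimension (Theorem 5.1).

In [DS3] they showed that Green currents have Hölder continuous super-potentials and are unique in their cohomology classes. For cohomologically hyperbolic $f$ they also constructed measures of maximal entropy, assuming that the eigenvalues of maximal modulus have no nontrivial Jordan block.

The finer theory assumes simple action. This includes uniqueness of the measure of maximal entropy (De Thélin–Dinh [DD]), exponential mixing (Dinh–Sibony [DS4], Bianchi–Dinh [BD]), and the counting and equidistribution of periodic points (Dinh–Nguyên–Vu [DNV], Luo–Zhou [LZ1]). Under cohomological hyperbolicity alone, the best result I know is that there are finitely many ergodic measures of maximal entropy (Luo–Zhou [LZ2]).

Simplicity of $d_p$ at a break was known for surfaces (Cantat [C]) and for $p=1$ (Truong [T]). For automorphisms, duality then gives $p=k-1$.

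For general $p$, Hu [H] recently extended work of Boucksom–Favre–Jonsson [BFJ] and Dang–Favre [DF]. He proved that at a break, $\deg_p(f^n)=c\,d_p^n+O(\rho^n)$ for every $\rho>s_p$. For holomorphic maps this excludes nontrivial Jordan blocks of modulus $d_p$. However, it concerns a single matrix coefficient of $(f^n)^*$. It does not give the multiplicity of $d_p$, nor control eigenvalues that this coefficient does not see.

### New results

**Theorem A (spectral gap).** *Let $f$ be a dominant meromorphic self-map of $X$, and let $1\le p\le k-1$.*

1. *Suppose that $f$ is holomorphic, or more generally that $(f^n)^*=(f^*)^n$ on $H^{p,p}$ for all $n$. Then at most one eigenvalue of $f^*$ on $H^{p,p}(X,\mathbb C)$, counted with algebraic multiplicity, has modulus larger than $s_p$. If $p$ is a break, there is exactly one, and it equals $d_p$.*
2. *If $p$ is a break, then with no further assumption there is a rank one operator $P$ on $H^{p,p}(X,\mathbb R)$ such that $\int_XP[\omega^p]\wedge\omega^q>0$ and*
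$$(f^n)^*=d_p^n\,P+O(\rho^n)\qquad\text{for every }\rho>s_p .$$

The bound in (1) is attained by every automorphism of a torus (§6). The next two theorems strengthen Theorems 4.1 and 5.1 of [DS1].

**Theorem B (Green currents).** *Let $f$ be an automorphism.*

1. *Let $p$ be a break with $d_p>d_{p-1}$. There is exactly one positive closed $(p,p)$-current $T$ of mass $1$ with $f^*T=d_pT$. It is extremal in the cone of positive closed currents. For every positive closed $(p,p)$-current $S$,*
$$d_p^{-n}(f^n)^*S\longrightarrow c(S)\,T,$$
*where $c(S)$ depends linearly on the class $[S]$, and $c(\omega^p)>0$.*
2. *Assume only that $h(f)>0$. Let $m$ and $m'$ be the first and last indices at which $d_j$ is maximal. Up to scalars, there are unique nonzero positive closed currents $T^+$ and $T^-$, of bidegrees $(m,m)$ and $(k-m',k-m')$, with*
$$f^*T^+=e^{h(f)}T^+,\qquad f_*T^-=e^{h(f)}T^- .$$
*Their product $T^+\wedge T^-$ is a nonzero invariant positive closed current.*

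**Theorem C (equilibrium measure).** *Every cohomologically hyperbolic automorphism has simple action on cohomology. Consequently, if $d_p$ is its largest dynamical degree, the probability measure $\mu$ proportional to $T^+\wedge T^-$ has the following properties.*

1. *It is the unique measure of maximal entropy. It is hyperbolic and has Hölder continuous super-potentials.*
2. *It is exponentially mixing of all orders for Hölder observables, and these satisfy the central limit theorem. In particular, if $\max(d_{p-1},d_{p+1})<\delta<d_p$, then*
$$\Big|\int\varphi\,(\psi\circ f^n)\,d\mu-\int\varphi\,d\mu\int\psi\,d\mu\Big|\le C_\delta\,(\delta/d_p)^{n/2}\,\|\varphi\|_{C^2}\|\psi\|_{C^2}.$$
3. *It is Bernoulli. If $Q_n$ is the set of isolated fixed points of $f^n$ counted with multiplicity, or the set of saddle ones, then $d_p^{-n}\sum_{x\in Q_n}\delta_x\to\mu$.*

The new part of Theorem C is its first sentence, together with the fact that the mixing rate can be bounded using the dynamical degrees alone. Properties (1)–(3) then follow from the works cited above. To my knowledge, Theorem A(1), Theorem B(1) and Theorem C were not known in general for any $2\le p\le k-2$.

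All three theorems come from the following inequality. Here $\|a\|_\alpha$ is the supremum of the pointwise norm $|a|_\alpha$ defined in §2.

**Theorem D.** *Let $Z$ be a compact complex manifold of dimension $k=p+q$, where $p,q\ge1$. Let $\alpha,\beta$ be Kähler forms on $Z$, and put $V_j=\int_Z\alpha^j\wedge\beta^{k-j}$. For all smooth real closed forms $a$ and $b$ of bidegrees $(p,p)$ and $(q,q)$,*
$$\Big|\int_Z a\wedge b-\frac1{V_p}\int_Z a\wedge\beta^q\int_Z\alpha^p\wedge b\Big|\le 3M^3\sqrt{V_{p-1}V_{p+1}}\;\|a\|_\alpha\|b\|_\beta,$$
*where $M=1+\binom kp^{1/2}$.*

The constant does not depend on $Z$, $\alpha$ or $\beta$. The classes of $a$ and $b$ need not lie in the algebra generated by $H^{1,1}$.

The proof makes a $(1,1)$-form pointwise primitive by solving a linear elliptic equation. This device comes from Gromov's proof of the Khovanskii–Teissier inequality [G]. We add a quantitative pointwise estimate that allows the primitive form to be paired with arbitrary forms of higher degree.

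## 2. Pointwise inequalities

For $t\in(0,\infty)^k$ and $I\subset\{1,\dots,k\}$, put $t_I=\prod_{i\in I}t_i$. Let $e_r(t)$ be the $r$-th elementary symmetric polynomial. We write $e_r(t|i)$ and $e_r(t|ij)$ when the indicated variables are omitted.

**Lemma 1.** *For $1\le p\le k-1$ and $x\in\mathbb R^k$,*
$$\Big(\sum_i x_i\,e_p(t|i)\Big)^2-e_{p+1}(t)\sum_{i\ne j}x_ix_j\,e_{p-1}(t|ij)\ \ge\ \sum_{|I|=p}t_I^2\Big(\sum_{i\notin I}x_i\Big)^2 .$$
*Here and below, sums over $i\neq j$ run over ordered pairs.*

The identities in the proof are classical. Similar computations are used for Hessian equations, for example in [GRW].

*Proof.* Write the left side as $\sum_{i,j}N_{ij}x_ix_j$ with $N$ symmetric. Then $N_{ii}=e_p(t|i)^2$. For $i\ne j$, put $c_r=e_r(t|ij)$. Then
$$N_{ij}=(c_p+t_jc_{p-1})(c_p+t_ic_{p-1})-\big(c_{p+1}+(t_i+t_j)c_p+t_it_jc_{p-1}\big)c_{p-1}=c_p^2-c_{p-1}c_{p+1}.$$

In any set of variables, the monomials of $e_p^2$ and of $e_{p-1}e_{p+1}$ have the form $t_K^2t_L$, with $K\cap L=\emptyset$, $|K|=p-r$ and $|L|=2r$. Their coefficients are $\binom{2r}r$ and $\binom{2r}{r-1}$ respectively, where $\binom0{-1}=0$. So the left side equals
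$$\sum_{r\ge0}\sum_{K,L}t_K^2t_L\left[\Big(\tbinom{2r}{r}-\tbinom{2r}{r-1}\Big)\Big(\sum_{i\notin K\cup L}x_i\Big)^2+\tbinom{2r}{r-1}\sum_{i\notin K\cup L}x_i^2\right].$$
Every term is nonnegative, and the terms with $r=0$ form the right side. ∎

We now work at one point of $Z$. Write $\alpha^{[j]}=\alpha^j/j!$, and likewise for $\beta$. Identify top-degree forms with numbers by means of a volume form, and put
$$\sigma_j=\alpha^{[j]}\wedge\beta^{[k-j]},\qquad \Omega=\alpha^{[p-1]}\wedge\beta^{[q-1]},\qquad Q(v)=-\,v\wedge v\wedge\Omega$$
for a real $(1,1)$-form $v$. The inequalities below are homogeneous in the volume form, so its choice does not matter.

Choose coordinates at the point such that
$$\beta=\sum_i\sqrt{-1}\,dz_i\wedge d\bar z_i,\qquad \alpha=\sum_i t_i\sqrt{-1}\,dz_i\wedge d\bar z_i,\qquad t_1\ge\dots\ge t_k>0 .$$
With the volume form $\beta^{[k]}$ we have $\sigma_j=e_j(t)$. Write forms of bidegrees $(p,p)$ and $(q,q)$ as
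$$a=(\sqrt{-1})^{p^2}\sum_{|I|=|J|=p}a_{IJ}\sqrt{t_It_J}\;dz_I\wedge d\bar z_J,\qquad b=(\sqrt{-1})^{q^2}\sum_{|I|=|J|=q}b_{IJ}\;dz_I\wedge d\bar z_J .$$
Their Hermitian norms for $\alpha$ and $\beta$ respectively are given by $|a|_\alpha^2=\sum|a_{IJ}|^2$ and $|b|_\beta^2=\sum|b_{IJ}|^2$. In particular,
$$|\alpha^{[p]}|_\alpha=|\beta^{[q]}|_\beta=M-1 .$$
Only diagonal coefficients contribute to the following three products, so
$$|a\wedge\beta^{[q]}|\le\sigma_p|a|_\alpha,\qquad|\alpha^{[p]}\wedge b|\le\sigma_p|b|_\beta,\qquad|\alpha^{[p-1]}\wedge\beta\wedge b|\le(q+1)\,\sigma_{p-1}|b|_\beta. \tag{1}$$

**Lemma 2.** *Let $v$ be a real $(1,1)$-form with $v\wedge\alpha^{[p]}\wedge\beta^{[q-1]}=0$. Then $Q(v)\ge0$, and for every $(p,p)$-form $a$,*
$$|v\wedge a\wedge\beta^{[q-1]}|^2\le|a|_\alpha^2\;\sigma_{p+1}\,Q(v).$$

*Proof.* Write $v=\sum v_{ij}\sqrt{-1}\,dz_i\wedge d\bar z_j$ and $x_i=v_{ii}$. The hypothesis says that $\sum_ix_ie_p(t|i)=0$. Also
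$$Q(v)=\sum_{i\ne j}\big(|v_{ij}|^2-x_ix_j\big)\,e_{p-1}(t|ij).$$
Expanding the wedge product gives
$$v\wedge a\wedge\beta^{[q-1]}=\sum_{|I|=p}a_{II}\,t_I\sum_{i\notin I}x_i+\sum_{i\ne j}\sum_K\pm\,a_{K\cup\{j\},\,K\cup\{i\}}\;t_K\sqrt{t_it_j}\;v_{ij},$$
where $K$ runs over the sets of size $p-1$ containing neither $i$ nor $j$. Each coefficient $a_{IJ}$ occurs at most once. By Cauchy–Schwarz, the squared modulus of this expression is at most $|a|_\alpha^2(\Sigma_1+\Sigma_2)$, where
$$\Sigma_1=\sum_{|I|=p}t_I^2\Big(\sum_{i\notin I}x_i\Big)^2,\qquad\Sigma_2=\sum_{i\ne j}|v_{ij}|^2\sum_Kt_K^2\,t_it_j .$$

Lemma 1 and the hypothesis give
$$\Sigma_1\le-\sigma_{p+1}\sum_{i\ne j}x_ix_j\,e_{p-1}(t|ij).$$
Since $t_Kt_it_j\le\sigma_{p+1}$ and $\sum_Kt_K=e_{p-1}(t|ij)$, we also have
$$\Sigma_2\le\sigma_{p+1}\sum_{i\ne j}|v_{ij}|^2e_{p-1}(t|ij).$$
Hence $0\le\Sigma_1+\Sigma_2\le\sigma_{p+1}Q(v)$, which proves both claims. ∎

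**Lemma 3.** *Let $b'$ be a $(q,q)$-form with $\alpha^p\wedge b'=0$.*

1. *For every $(p,p)$-form $a$, we have $|a\wedge b'|\le M\,|a|_\alpha|b'|_\beta\sqrt{\sigma_{p-1}\sigma_{p+1}}$.*
2. *For every $v$ as in Lemma 2, we have $|v\wedge\alpha^{[p-1]}\wedge b'|^2\le|b'|_\beta^2\;\sigma_{p-1}\,Q(v)$.*

*Proof.* (1) Let $I_0=\{1,\dots,p\}$ and $a'=a-a_{I_0I_0}\alpha^{[p]}$. Then $|a'|_\alpha\le M|a|_\alpha$ and $a'_{I_0I_0}=0$. Moreover,
$$a\wedge b'=a'\wedge b'=\sum_{I,J}\pm\sqrt{t_It_J}\;a'_{IJ}\,b'_{I^cJ^c}.$$
If $(I,J)\ne(I_0,I_0)$, then
$$t_It_J\le(t_1\cdots t_p)(t_1\cdots t_{p-1}t_{p+1})=(t_1\cdots t_{p-1})(t_1\cdots t_{p+1})\le\sigma_{p-1}\sigma_{p+1}.$$
Cauchy–Schwarz now gives the claim.

(2) Choose $c\in\mathbb R$ such that $w=v-c\alpha$ satisfies $w\wedge\alpha^{[p-1]}\wedge\beta^{[q]}=0$. Since $v\wedge\alpha\wedge\Omega=0$,
$$Q(w)=Q(v)-c^2\alpha^2\wedge\Omega\le Q(v).$$
Since $\alpha^p\wedge b'=0$, we have $v\wedge\alpha^{[p-1]}\wedge b'=w\wedge\alpha^{[p-1]}\wedge b'$. Apply Lemma 2 to $w$ and $b'$, with $(\alpha,p)$ and $(\beta,q)$ exchanged. This exchange preserves $Q$ and replaces $\sigma_{p+1}$ by $\sigma_{p-1}$. ∎

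## 3. Proof of Theorem D

We use the volume form $\beta^{[k]}$ on $Z$. Note that $\int_Z\sigma_j=V_j/(j!\,(k-j)!)\le V_j$ and that $M\ge2$.

**Step 1: reduction.** Let $c=\int\alpha^{[p]}\wedge b\,\big/\int\sigma_p$ and $b_0=b-c\beta^{[q]}$. The left side of the inequality in Theorem D equals $|\int a\wedge b_0|$, and $\int\alpha^p\wedge b_0=0$. By (1), $|c|\le\|b\|_\beta$, so $\|b_0\|_\beta\le M\|b\|_\beta$. It therefore suffices to prove
$$\Big|\int a\wedge b\Big|\le3M^2\sqrt{V_{p-1}V_{p+1}}\quad\text{when}\quad\|a\|_\alpha\le1,\quad\|b\|_\beta\le1,\quad\int\alpha^p\wedge b=0. \tag{2}$$

Under these assumptions, define a smooth real function $\psi$ and a form $b'$ by
$$\alpha^{[p]}\wedge b=\psi\,\alpha^{[p]}\wedge\beta^{[q]},\qquad b=\psi\,\beta^{[q]}+b' .$$
Then $|\psi|\le1$, $|b'|_\beta\le M$ and $\alpha^p\wedge b'=0$ at every point. The form $b'$ need not be closed.

**Step 2: an elliptic equation.** Consider the operator on real functions
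$$\mathcal Lu=\sqrt{-1}\,\partial\bar\partial u\wedge\alpha^{[p]}\wedge\beta^{[q-1]} .$$
It is elliptic because $e_p(t|i)>0$ for all $i$. Since $\alpha$ and $\beta$ are closed, it is formally self-adjoint, and
$$\int u\,\mathcal Lu=-\int\sqrt{-1}\,\partial u\wedge\bar\partial u\wedge\alpha^{[p]}\wedge\beta^{[q-1]}.$$
As $Z$ is connected, its kernel consists of the constants. We have $\int\alpha^{[p]}\wedge b=0$, so the Fredholm alternative gives a smooth real $u$ with $\mathcal Lu=\alpha^{[p]}\wedge b$.

Put
$$\theta=\sqrt{-1}\,\partial\bar\partial u,\qquad v=\theta-\frac\psi q\,\beta .$$
Then
$$v\wedge\beta^{[q-1]}=\theta\wedge\beta^{[q-1]}-\psi\,\beta^{[q]}. \tag{3}$$
Wedging with $\alpha^{[p]}$ gives $v\wedge\alpha^{[p]}\wedge\beta^{[q-1]}=0$. So Lemmas 2 and 3 apply to $v$ at every point. In particular $E:=\int Q(v)\ge0$.

**Step 3: the energy estimate.** Since $\beta\wedge\Omega=q\,\alpha^{[p-1]}\wedge\beta^{[q]}$,
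$$Q(v)=-\theta^2\wedge\Omega+2\,\theta\wedge\alpha^{[p-1]}\wedge\psi\beta^{[q]}-\frac{\psi^2}{q^2}\,\beta^2\wedge\Omega .$$
The last term is nonpositive. By Stokes' theorem, $\int\theta^2\wedge\Omega=0$. Since $b$ is closed, also $\int\theta\wedge\alpha^{[p-1]}\wedge b=0$. Substituting $\psi\beta^{[q]}=b-b'$, we obtain
$$E\le-2\int\theta\wedge\alpha^{[p-1]}\wedge b'=-2\int v\wedge\alpha^{[p-1]}\wedge b'-\frac2q\int\psi\,\beta\wedge\alpha^{[p-1]}\wedge b' .$$
Bound the first integral by Lemma 3(2) and Cauchy–Schwarz, and the second by (1). This gives
$$E\le2M\sqrt{V_{p-1}E}+4M\,V_{p-1}.$$
Solving this quadratic inequality in $\sqrt E$,
$$\sqrt E\le\big(M+\sqrt{M^2+4M}\,\big)\sqrt{V_{p-1}}\le3M\sqrt{V_{p-1}}. \tag{4}$$

**Step 4: conclusion.** Since $a$ is closed, $\int a\wedge\theta\wedge\beta^{[q-1]}=0$. Hence, by (3),
$$\int a\wedge b=\int a\wedge b'+\int a\wedge\psi\beta^{[q]}=\int a\wedge b'-\int v\wedge a\wedge\beta^{[q-1]} .$$
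By Lemma 3(1), Lemma 2, Cauchy–Schwarz and (4),
$$\Big|\int a\wedge b\Big|\le M^2\sqrt{V_{p-1}V_{p+1}}+\sqrt{V_{p+1}E}\le(M^2+3M)\sqrt{V_{p-1}V_{p+1}} .$$
Since $M^2+3M\le3M^2$, this proves (2). ∎

## 4. The spectral gap

Write $\langle a,b\rangle$ for the integral of $a\wedge b$.

**Proposition 4.** *Let $\phi$ be a dominant meromorphic self-map of $(X,\omega)$. For smooth real closed forms $a,b$ of bidegrees $(p,p)$ and $(q,q)$, put*
$$R_\phi(a,b)=\frac{\langle\phi^*a,\omega^q\rangle\,\langle\phi^*(\omega^p),b\rangle}{\deg_p(\phi)} .$$
*Then $|R_\phi(a,b)|\le\deg_p(\phi)\,\|a\|_\omega\|b\|_\omega$, and*
$$\big|\langle\phi^*a,b\rangle-R_\phi(a,b)\big|\le3M^3\sqrt{\deg_{p-1}(\phi)\deg_{p+1}(\phi)}\;\|a\|_\omega\|b\|_\omega .$$

*Proof.* If $\phi$ is an automorphism, apply (1) and Theorem D on $X$ to $\phi^*a$ and $b$, with $\alpha=\phi^*\omega$ and $\beta=\omega$. The point is that $\|\phi^*a\|_{\phi^*\omega}=\|a\|_\omega$.

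In general, let $(Z,\kappa)$ be a Kähler resolution of the graph of $\phi$, with projections $\pi_1$ and $\pi_2=\phi\circ\pi_1$. The graph is irreducible, so $Z$ is connected. By definition, $\langle\phi^*a,b\rangle=\int_Z\pi_2^*a\wedge\pi_1^*b$. For $\varepsilon>0$ take
$$\alpha=\pi_2^*\omega+\varepsilon\kappa,\qquad\beta=\pi_1^*\omega+\varepsilon\kappa .$$
The differential of $\pi_2:(Z,\alpha)\to(X,\omega)$ has norm at most $1$, so $\|\pi_2^*a\|_\alpha\le\|a\|_\omega$. Likewise $\|\pi_1^*b\|_\beta\le\|b\|_\omega$. Apply (1) and Theorem D to these forms, and let $\varepsilon\to0$. In the limit, $V_j\to\deg_j(\phi)>0$. ∎

We write $x_n=O^*(r^n)$ if $\limsup|x_n|^{1/n}\le r$.

### Proof of Theorem A(1)

Fix a Euclidean norm on $H^{p,p}(X,\mathbb R)$. Apply Proposition 4 to $\phi=f^n$ and to fixed forms representing bases of $H^{p,p}$ and $H^{q,q}$. By Poincaré duality, $(f^n)^*$ differs from an operator of rank one by $O^*(s_p^n)$. Its second singular value is therefore $O^*(s_p^n)$. Its first singular value is $O^*(d_p^n)$.

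Order the eigenvalues of $f^*$, with multiplicity, so that $d_p=|\lambda_1|\ge|\lambda_2|\ge\cdots$. If there are at least two, then $(\lambda_1\lambda_2)^n$ is an eigenvalue of $\bigwedge^2(f^n)^*$. The norm of this operator is the product of the first two singular values. Hence $|\lambda_1\lambda_2|\le d_ps_p$, that is, $|\lambda_2|\le s_p$.

If $p$ is a break, then $d_p^{-n}(f^*)^n$ converges by part (2), which is proved independently below. So $\lambda_1=d_p$. ∎

### Proof of Theorem A(2)

We compare the times $0,1,n,n+1$, as Hu [H] does for the degree sequence. Put $d=d_p$, $s=s_p$ and $r=s/d<1$. Set
$$B_n(a,b)=\langle(f^n)^*a,b\rangle,\qquad D_n=B_n(\omega^p,\omega^q)=\deg_p(f^n).$$
Choose a compact Kähler manifold $Y$ and a bimeromorphic morphism $\pi:Y\to X$ such that $g=f\circ\pi$ is holomorphic. The map $F=\pi^{-1}\circ f\circ\pi$ has the same dynamical degrees as $f$.

All the pairings below can be computed on dense Zariski open sets, and $f$ has topological degree $d_k$. So for $n\ge1$,
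$$\begin{aligned}
\langle(F^n)^*g^*a,\pi^*b\rangle&=B_{n+1}(a,b),&\qquad\langle(F^n)^*g^*a,g^*b\rangle&=d_k\,B_n(a,b),\\
\langle(F^n)^*\pi^*a,\pi^*b\rangle&=B_n(a,b),&\qquad\langle(F^n)^*\pi^*a,g^*b\rangle&=d_k\,B_{n-1}(a,b).
\end{aligned}$$

Fix smooth real closed forms $a_1,a_2$ of bidegree $(p,p)$ and $b_1,b_2$ of bidegree $(q,q)$ on $Y$. By Proposition 4, the matrix $\big(\langle(F^n)^*a_i,b_j\rangle\big)$ is the sum of a matrix of rank at most one with entries $O^*(d^n)$ and a matrix with entries $O^*(s^n)$. Its determinant is therefore $O^*((ds)^n)$.

We use the following three choices of $(a_1,a_2;b_1,b_2)$:
$$(g^*\omega^p,\pi^*\omega^p;\ \pi^*\omega^q,g^*\omega^q),\qquad(g^*a,g^*\omega^p;\ \pi^*\omega^q,g^*\omega^q),\qquad(g^*\omega^p,\pi^*\omega^p;\ \pi^*b,\pi^*\omega^q).$$
Divide the first determinant by $d_kD_nD_{n-1}$, the second by $d_kD_nD_{n+1}$, and the third by $D_nD_{n+1}$. Since $D_n^{1/n}\to d$, each of the quantities
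$$\frac{D_{n+1}}{D_n}-\frac{D_n}{D_{n-1}},\qquad\frac{B_{n+1}(a,\omega^q)}{D_{n+1}}-\frac{B_n(a,\omega^q)}{D_n},\qquad\frac{B_{n+1}(\omega^p,b)}{D_{n+1}}-\frac{B_n(\omega^p,b)}{D_n}$$
is $O^*(r^n)$.

By the first estimate, $D_{n+1}/D_n$ converges. Its limit must be $d$, and $D_{n+1}/(dD_n)=1+O^*(r^n)$. The infinite product of these positive numbers converges to a nonzero limit. Thus $d^{-n}D_n=c+O^*(r^n)$ with $c>0$, which is Hu's asymptotic.

The other two estimates give linear forms $\ell$ on $H^{p,p}$ and $\ell'$ on $H^{q,q}$ such that
$$\frac{B_n(a,\omega^q)}{D_n}=\ell(a)+O^*(r^n),\qquad\frac{B_n(\omega^p,b)}{D_n}=\ell'(b)+O^*(r^n),\qquad\ell(\omega^p)=\ell'(\omega^q)=1 .$$
Proposition 4, applied now to $f^n$ on $X$, yields
$$B_n(a,b)=c\,d^n\,\ell(a)\,\ell'(b)+O^*(s^n).$$
The operator $P$ defined by $\langle Pa,b\rangle=c\,\ell(a)\ell'(b)$ has the required properties. ∎

Theorem A also has an arithmetic consequence.

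**Corollary 5.** *If $f$ is an automorphism and $p$ is a break, every Galois conjugate of $d_p$ other than itself has modulus at most $s_p$. In particular, if $h(f)>0$, then $e^{h(f)}$ is a Perron number: an algebraic integer strictly larger than the moduli of its other conjugates.*

*Proof.* By Dinh [D], the spectral radius of $f^*$ on $H^{i,j}$ is at most $\sqrt{d_id_j}$. Log-concavity gives $d_{p-j}d_{p+j}\le s_p^2$ for $j\ge1$. Together with Theorem A(1), this shows that every eigenvalue on $H^{2p}(X,\mathbb C)$ other than $d_p$ has modulus at most $s_p$. The characteristic polynomial on this space is monic with integer coefficients, which proves the first claim. For the second, the first index at which $d_j$ is maximal is a break. ∎

## 5. Green currents and the equilibrium measure

In this section $f$ is an automorphism. We use two results of [DS3].

* **(U)** Let $V\subset H^{p,p}(X,\mathbb R)$ be an $f^*$-invariant subspace on which all eigenvalues have modulus larger than $d_{p-1}$. Then each class in $V$ contains at most one positive closed current. This is the theorem stated in the introduction of [DS3].
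* **(W)** If $d_p>d_{p-1}$, the Green $(p,p)$-currents have Hölder continuous super-potentials (Theorem 4.2.1). The product of such a current with a positive closed current $R$ is well defined and depends continuously on $R$ (Theorem 3.3.2).

### Proof of Theorem B(1)

By Theorem A, $d_p^{-n}(f^n)^*\to P$, and $P$ is a projection onto the eigenline $V$ of $d_p$. Since $d_p>d_{p-1}$, (U) applies to $V$.

Let $S$ be positive and closed. The classes of the currents $d_p^{-n}(f^n)^*S$ converge, so their masses are bounded. Every cluster value is a positive closed current in the class $P[S]\in V$. By (U), the sequence converges.

For $S=\omega^p$ the limit is nonzero, because $\langle P[\omega^p],\omega^q\rangle>0$. Let $T$ be this limit, normalized to mass $1$. Then $f^*T=d_pT$, and $[T]$ spans $V$.

For general $S$, put $c(S)=\langle P[S],\omega^q\rangle\ge0$. Then $P[S]=c(S)[T]$, so the limit is $c(S)T$ by (U). In particular, $f^*S=d_pS$ forces $S=c(S)T$. This proves uniqueness.

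For extremality we argue as in [DS1]. Let $S$ be closed with $0\le S\le T$. The currents $S_n=d_p^n(f^n)_*S$ satisfy $0\le S_n\le T$, so their classes are bounded. Hence
$$[S]=d_p^{-n}(f^n)^*[S_n]=P[S_n]+o(1).$$
It follows that $[S]\in V$. By (U), $S$ is a multiple of $T$. ∎

### Proof of Theorem B(2)

Put $d=e^{h(f)}>1$. Since $d_0=d_k=1$, we have $1\le m\le m'\le k-1$. Both $m$ and $m'$ are breaks, and $d_j(f^{-1})=d_{k-j}(f)$. Part (1), applied to $(f,m)$ and to $(f^{-1},k-m')$, gives existence and uniqueness of $T^\pm$. We may take
$$T^+=\lim d^{-n}(f^n)^*\omega^m,\qquad T^-=\lim R_n,\quad\text{where } R_n=d^{-n}(f^n)_*\omega^{k-m'} .$$
By (W), $T^+\wedge T^-=\lim T^+\wedge R_n$. This current is therefore positive and closed, with class $[T^+]\smile[T^-]$. It is invariant because $f_*(T^+\wedge R_n)=T^+\wedge R_{n+1}$.

To show that it is nonzero we use a reverse Khovanskii–Teissier inequality, in the spirit of [HX]. Put $\ell=m'-m$, $\xi=(f^n)^*\omega$ and $\eta=(f^n)_*\omega$. For $0\le i\le m$ and $0\le j\le\ell$, set
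$$G(i,j)=\int_X\xi^i\wedge\omega^{m'-i-j}\wedge\eta^{k-m'+j}>0 .$$
For $i<m$ and $j<\ell$, consider the bilinear form on $H^{1,1}(X,\mathbb R)$
$$H(x,y)=\int_X x\wedge y\wedge\xi^i\wedge\omega^{m'-i-j-2}\wedge\eta^{k-m'+j}.$$
By the mixed Hodge index theorem [G, DN], $H$ is negative definite on the $H$-orthogonal complement of $[\omega]$.

Write $[\xi]=x[\omega]+\xi'$ and $[\eta]=y[\omega]+\eta'$, with $\xi',\eta'$ in that complement and $x,y>0$. Since $H(\xi,\xi)$ and $H(\eta,\eta)$ are positive, Cauchy–Schwarz gives $|H(\xi',\eta')|\le xy\,H(\omega,\omega)$. Thus $H(\xi,\eta)H(\omega,\omega)\le2H(\xi,\omega)H(\eta,\omega)$, that is,
$$G(i+1,j+1)\,G(i,j)\le2\,G(i+1,j)\,G(i,j+1).$$
Multiplying over all such $i,j$ gives
$$G(m,\ell)\,G(0,0)\le2^{m\ell}\,G(m,0)\,G(0,\ell),$$
which is trivially true also when $\ell=0$.

Now $G(m,\ell)=\deg_m(f^{2n})$, $G(0,0)=\deg_{m'}(f^n)$ and $G(0,\ell)=\deg_m(f^n)$. By Theorem A(2), these are comparable to $d^{2n}$, $d^n$ and $d^n$. So $d^{-2n}G(m,0)$ is bounded below by a positive constant. Its limit is $[T^+]\smile[T^-]\smile[\omega]^\ell$, which is the mass of $T^+\wedge T^-$. ∎

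### Proof of Theorem C

Suppose that $d_p>d_j$ for all $j\ne p$. Then $1\le p\le k-1$, and
$$s_p\le\max(d_{p-1},d_{p+1})<d_p .$$
By Theorem A(1), $d_p$ is an algebraically simple eigenvalue on $H^{p,p}$, and every other eigenvalue there has modulus at most $s_p$. So the action is simple.

By Dinh's bound quoted in Corollary 5, the spectral radius on every other $H^{i,j}$ is smaller than $d_p$. So the action is also simple in the sense of [DD], where the whole cohomology ring is used.

The following theorems are known for automorphisms with simple action, and they now apply to $f$.

1. The measure $\mu$ has maximal entropy, is hyperbolic, and has Hölder continuous super-potentials [DS3, Theorem 4.4.2]. It is the only invariant probability measure of maximal entropy [DD, Theorem 1.2].
2. Exponential mixing of all orders and the central limit theorem hold for Hölder observables [BD, Theorem 1.2 and Corollary 1.3]. For $C^2$ observables the rate is $(\delta/d_p)^{n/2}$, for any $\delta<d_p$ that exceeds the other dynamical degrees and the moduli of the other eigenvalues on $H^{p,p}$. By log-concavity and Theorem A(1), this condition reduces to $\delta>\max(d_{p-1},d_{p+1})$.
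3. The number of isolated fixed points of $f^n$, with multiplicity, is at most $d_p^n+o(d_p^n)$ [DNV, Theorem 1.3]. Under this bound the measure of maximal entropy is Bernoulli [LZ2, Theorem 1.1]. The isolated periodic points, and the saddle ones, equidistribute to $\mu$ [LZ1, Theorem 1.2]. ∎

The preprints [LZ1, LZ2] are used only for property (3).

## 6. Sharpness

**The bound $s_p$ is optimal for every $k$ and $p$.** Let $f$ be an automorphism of a complex torus whose linear part has eigenvalues $\gamma_1,\dots,\gamma_k$, with $|\gamma_1|\ge\dots\ge|\gamma_k|$. The eigenvalues of $f^*$ on $H^{p,p}$ are the products $\gamma_I\overline{\gamma_J}$ with $|I|=|J|=p$. So $d_p=|\gamma_1\cdots\gamma_p|^2$, and the second eigenvalue has modulus exactly
$$d_p\,|\gamma_{p+1}/\gamma_p|=\sqrt{d_{p-1}d_{p+1}} .$$

**Theorem B(1) can fail away from breaks.** Let $g$ be an automorphism of a Kähler surface $S$ with $\lambda=d_1(g)>1$. For $g\times g$ on $S\times S$ we have $d_0=1$, $d_1=\lambda$ and $d_2=\lambda^2$. Thus $d_1>d_0$, but $p=1$ is not a break. The pullbacks of the Green current of $g$ by the two projections are non-proportional Green $(1,1)$-currents.

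**The hypothesis of Theorem C cannot be dropped.** For $g\times\mathrm{id}$ on $S\times\mathbb P^1$ we have $d_1=d_2=\lambda$. Each fibre $S\times\{z\}$ carries a measure of maximal entropy, and every ergodic measure is carried by one such hypersurface.
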